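\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\diam}{diam}
\def\ZZ{{\mathbb Z}}
\def\FF{{\mathbb F}_2}
\def\PP{{\mathcal P}}
\def\QQ{{\mathcal Q}}
\def\SS{{\mathcal S}}
\def\XX{{\mathcal X}}
\renewcommand{\qedsymbol}{$\blacksquare$}
\numberwithin{equation}{section}

\title[Property C and decomposition complexity]{Asymptotic property C does not imply finite decomposition complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
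There are two standard ways of enlarging the class of metric spaces of finite asymptotic dimension: the asymptotic property C of Dranishnikov and the finite decomposition complexity of Guentner, Tessera and Yu. We construct a connected graph of maximal degree three that has the first property and not the second. It does not even have weak finite decomposition complexity. Consequently, the straight finite decomposition complexity of Dranishnikov and Zarichnyi is strictly weaker than finite decomposition complexity. The proof rests on a homological covering theorem for products of one-dimensional skeleta. As a complement, we show that the Dydak--Mitra characterization of asymptotic dimension by extensions of slowly oscillating functions holds in the whole class of spaces of straight finite decomposition complexity.
\end{abstract}

\maketitle

\section{Introduction}

\textbf{Asymptotic dimension} is Gromov's large scale counterpart of covering dimension. Several of its basic theorems were proved under the assumption that it is finite. For instance, Dydak and Mitra \cite{DM} showed, under this assumption, that $\asdim X\le n$ exactly when slowly oscillating functions from subsets of $X$ to $S^n$ extend over $X$. From this they recovered the equality $\dim\nu X=\asdim X$ of \cite{DKU} and \cite{Dr} for the Higson corona $\nu X$ of a proper space. One would like to know what should replace finiteness in such theorems, that is, which spaces are infinite-dimensional only in a mild way.

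Two answers are in common use. The first is \textbf{asymptotic property C}, which Dranishnikov \cite{Dr} obtained by dualizing Haver's property C. The second is \textbf{finite decomposition complexity} (FDC). Guentner, Tessera and Yu introduced it in their work on the stable Borel conjecture, and they proved it for all countable linear groups and all countable elementary amenable groups \cite{GTY1,GTY2}.

Both properties ask for decompositions of a space at a sequence of scales. In property C the whole sequence is known in advance. In FDC each scale is chosen by an opponent who has seen the previous decompositions. In order to compare them, Dranishnikov and Zarichnyi \cite{DZ} defined \textbf{straight FDC}, the version of FDC in which the scales are announced at the start, and observed that
$$\text{FDC}\ \Longrightarrow\ \text{straight FDC}\ \Longleftarrow\ \text{asymptotic property C}.$$
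Their work left open whether straight FDC implies FDC, and whether either of the two outer properties implies the other. See \cite{DV,RR} for further study of these classes. We know of no earlier example that separates any two of the three.

Say that a metric space has \textbf{$r$-dimension zero} if its $r$-components are uniformly bounded. Here is our main result.

\begin{Theorem}\label{Main}
There is a connected graph $X$ of maximal degree $3$ with the following properties.
\begin{itemize}
\item[a.] For every $r>0$ there is an integer $\alpha$ such that, for every $R>0$, $X$ is the union of two sets of $r$-dimension zero and $\alpha$ sets of $R$-dimension zero. In particular, $X$ has asymptotic property C.
\item[b.] $X$ does not have weak finite decomposition complexity. In particular, it does not have FDC.
\end{itemize}
\end{Theorem}

\begin{Corollary}\label{MainCor}
Neither asymptotic property C nor straight FDC implies FDC, even for spaces of bounded geometry.
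\end{Corollary}

Condition a) is a very strong form of property C. It says that $X$ has an APD profile $(2,\alpha)$ in the sense of Dydak \cite{Dy}, and it implies that Radul's transfinite asymptotic dimension \cite{Ra} of $X$ is at most $\omega+1$. Thus the two theories part just above the finite-dimensional range. One may view $X$ as a large scale relative of Pol's compactum \cite{Pol}, which has property C and is not countable-dimensional, although the constructions are unrelated.

The difficulty is that no argument with scales fixed in advance can prove b), since it would rule out straight FDC as well. We build $X$ by iterating two operations: taking products, and replacing a complex by a subdivision of its $1$-skeleton. The factors of each product become complicated in disjoint ranges of scales. If the scales are known, only one factor needs attention. It is a graph with long edges, so two colors take care of it, and this gives a). If the scales are not known, all the factors have to be simplified at once. Theorem \ref{Skeleta}, the main new tool, shows that this is impossible when there are many of them.

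Some ingredients have a history. Skeleta of grids with large mesh were used by Wu and Zhu \cite{WZ} to construct spaces of given transfinite dimension. The shifted cuts in Proposition \ref{Cuts} adapt a device of Yamauchi \cite{Ya} and Dydak \cite{Dy}. Chain complexes with control over a metric space are a familiar tool; see \cite{Dr2,Ma} for their use in large scale dimension theory.

In the last section we return to the theorem of Dydak and Mitra. A short argument shows that straight FDC can replace finite asymptotic dimension there. By \ref{MainCor}, this covers strictly more spaces than FDC does.

We do not decide whether FDC implies asymptotic property C, and we do not know if $X$ can be replaced by a finitely generated group.

\section{Basic concepts}

\subsection{Property C and decomposition complexity}

The \textbf{$r$-components} of a metric space are the classes of the equivalence relation generated by $d(x,y)\le r$. A family of subsets is \textbf{$r$-disjoint} if $d(x,y)>r$ whenever $x$ and $y$ lie in distinct members. We write $N_r(A)$ for the closed $r$-neighborhood of $A$.

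\begin{Definition}[\cite{Dr}]
A metric space $X$ has \textbf{asymptotic property C} if for every sequence $r_1\le r_2\le\dots$ of positive numbers there is a finite cover $X=X_1\cup\dots\cup X_k$ in which $X_i$ has $r_i$-dimension zero.
\end{Definition}

A family $\PP$ of metric spaces is \textbf{bounded} if the diameters of its members are uniformly bounded. It is \textbf{$(n,r)$-decomposable} over a family $\QQ$ if every member of $\PP$ is a union of $n+1$ sets, each of which is an $r$-disjoint union of members of $\QQ$. We call these members the \textbf{pieces}, and we think of the $n+1$ sets as \textbf{colors}.

\begin{Definition}[\cite{GTY1,GTY2}]\label{DefFDC}
The families of \textbf{weak finite decomposition complexity} form the smallest class $\mathfrak D$ that contains the bounded families and has the following property:

if there is $n$ such that for every $r$ the family $\PP$ is $(n,r)$-decomposable over some $\QQ\in\mathfrak D$, then $\PP\in\mathfrak D$.

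Allowing only $n=1$ defines \textbf{FDC}. A space $X$ has one of these properties if the family $\{X\}$ does.
\end{Definition}

\begin{Definition}[\cite{DZ}]
$X$ has \textbf{straight FDC} if for every sequence $r_1<r_2<\dots$ of positive numbers there are families $\PP_0=\{X\},\PP_1,\dots,\PP_k$ such that $\PP_k$ is bounded and each $\PP_{i-1}$ is $(1,r_i)$-decomposable over $\PP_i$.
\end{Definition}

FDC implies weak FDC. Asymptotic property C implies straight FDC, as one sees by splitting off the sets $X_1,X_2,\dots$ one at a time. So \ref{MainCor} follows from \ref{Main}.

For $\lambda\ge1$, a function $g$ between metric spaces is a \textbf{$\lambda$-embedding} if
$$\lambda^{-1}d(x,y)-\lambda\le d(g(x),g(y))\le\lambda d(x,y)+\lambda$$
for all $x,y$. A composition of two such functions is again one, with a constant depending only on the two given constants. We let $\PP^{\lambda}$ be the class consisting of the empty space and all finite metric spaces that admit a $\lambda$-embedding into a member of $\PP$.

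\subsection{Graphs and their products}

Apart from the space $X$ itself, our graphs are finite, connected and simple. A product $W$ of graphs is a cube complex, whose cubes are products of vertices and edges. We denote its $k$-skeleton by $W^{(k)}$ and the set of vertices of a cube $\sigma$ by $|\sigma|$. As a metric space, $W$ is its set of vertices with the sum of the path metrics, and subsets of $W$ are sets of vertices.

A graph is \textbf{$a$-subdivided} if it arises from a graph of maximal degree at most $3$ by dividing every edge into $a$ edges. The original vertices are its \textbf{nodes}. The \textbf{height} $h(x)$ is the distance from $x$ to the set of nodes. It is a $1$-Lipschitz function.

\begin{Lemma}\label{Height}
Suppose $G$ is $a$-subdivided and $a>5s$. If $I$ is an interval of length at most $s$, then the $s$-components of $h^{-1}(I)$ have diameter at most $4s$.
\end{Lemma}

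\begin{proof}
If $I$ contains a number $\le s$, then $h\le2s$ on $h^{-1}(I)$. The $2s$-balls around the nodes are $s$-disjoint, so each $s$-component lies in one of them. Otherwise $h>s$ on $h^{-1}(I)$, and each $s$-component lies in a single subdivided edge. That edge meets $h^{-1}(I)$ in at most two arcs of length at most $s$, so the component has diameter at most $3s$.
\end{proof}

Let $H$ be a graph with at least one edge and of maximal degree at most $\Delta$. Replace each vertex $v$ by a path with $\deg v$ vertices, and attach the edges at $v$ to distinct vertices of that path. Then divide every edge into $a$ edges. The result is an $a$-subdivided graph $S_a(H)$, called the \textbf{$a$-stretching} of $H$. The choices made here will not matter.

Define $p\colon S_a(H)\to H$ as follows. The subdivided path replacing $v$ goes to $v$. Along a subdivided edge $uv$ of $H$, an initial segment goes to $u$ and the rest goes to $v$. The fibers of $p$ are connected, and so is $p^{-1}\{u,v\}$ for each edge $uv$. The fibers have diameter less than $(\Delta+1)a$, hence
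\begin{equation}\label{Stretch}
d(p(x),p(y))\le d(x,y)\le(\Delta+1)a\,\big(d(p(x),p(y))+1\big).
\end{equation}

\section{A graph with asymptotic property C}

In this section we construct $X$ and prove part a) of \ref{Main}.

\begin{Definition}\label{Admissible}
We define \textbf{admissible complexes} recursively. Each of them comes with a \textbf{mesh} $a(Y)$, a \textbf{width}, and a list of \textbf{children}. Let $a\ge2$ and $N\ge1$ be integers.

1. The box $[0,a]^N$ is admissible. It has mesh $a$, width $N$, and no children.

2. Suppose $Y_1,\dots,Y_N$ are admissible and
\begin{itemize}
\item[(i)] $a<a(Y_j)$ for all $j$,
\item[(ii)] $\diam Y_i\le a(Y_j)$ for $i<j$,
\item[(iii)] every child of every $Y_j$ has width at most $a$.
\end{itemize}
Then
$$Y=S_a\big(Y_1^{(1)}\big)\times\dots\times S_a\big(Y_N^{(1)}\big)$$
is admissible. It has mesh $a$, width $N$, and children $Y_1,\dots,Y_N$.
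\end{Definition}

An admissible complex of mesh $a$ and width $N$ is a product of $N$ graphs, each of them $a$-subdivided. Its cubes have diameter at most $N$, and its $1$-skeleton has maximal degree at most $3N$.

Let $\XX$ be the family of all admissible complexes of width $1$ whose child, if there is one, also has width $1$. Up to isomorphism this is a countable family of graphs of maximal degree at most $3$. Enumerate it. Take a ray with vertices $0,1,2,\dots$, and join its vertex $k^2$ by an edge to a vertex of degree $2$ of the $k$-th graph. The resulting graph is $X$. Every member of $\XX$ embeds isometrically in $X$.

\begin{Proposition}\label{Cuts}
For any integers $1\le r\le R$ there is $T$ with the following property. Suppose $A$ is a point or an $a$-subdivided graph with $a>5r$, and $F_i$ is an $a_i$-subdivided graph with $a_i>T$ for $i=1,\dots,m$. Then $A\times F_1\times\dots\times F_m$ is the union of two sets whose $r$-components, and $m2^m$ sets whose $R$-components, have diameter at most $4r+mT$.
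\end{Proposition}

\begin{proof}
Put $K=3^{4r+R+1}$, $P=2RK$ and $T=5P$.

Partition $A$ into \emph{cells}, namely the $r$-components of the sets
$$h^{-1}[qr,(q+1)r-1],\qquad q=0,1,2,\dots.$$
The parity of a cell is that of $q$. If $A$ is a point, it is a single even cell. Cells have diameter at most $4r$ by \ref{Height}, and the cells of either parity form an $r$-disjoint family. Since degrees are at most $3$, at most $K$ cells lie within distance $R$ of a given cell, counting that cell itself. Hence we can give each cell $C$ a label $k(C)\in\{0,\dots,K-1\}$ so that distinct cells at distance at most $R$ have distinct labels. Put
$$\Sigma_k=\{2Rk,\,2Rk+1,\dots,\,2Rk+R-1\}+P\ZZ.$$
The sets $\Sigma_0,\dots,\Sigma_{K-1}$ form an $R$-disjoint family in $\ZZ$.

Consider a point $(x,y_1,\dots,y_m)$, and let $C$ be the cell of $x$. If no $h(y_i)$ lies in $\Sigma_{k(C)}$, put the point in $U_0$ or $U_1$ according to the parity of $C$. Otherwise choose $i$ with $h(y_i)\in\Sigma_{k(C)}$ and put the point in $V_{i,\epsilon}$, where $\epsilon\in\{0,1\}^m$ lists the parities of the numbers $\lfloor h(y_l)/R\rfloor$.

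Along a chain in $U_0$ or $U_1$ with steps at most $r$, the cell $C$ does not change. Each $h(y_l)$ therefore stays in one gap of $\Sigma_{k(C)}$, which is an interval of length less than $P$.

Along a chain in $V_{i,\epsilon}$ with steps at most $R$, the number $h(y_i)$ stays in one set $\Sigma_k$. So the label of the cell does not change, and then neither does the cell. Each $h(y_l)$ stays in one interval of length less than $R$.

In both cases \ref{Height}, with $s=P$, confines each $y_l$ to a set of diameter at most $4P$. The bound follows.
\end{proof}

\begin{Proposition}\label{Uniform}
For every integer $r\ge1$ there is $\alpha$ such that for every integer $R\ge r$ there is $D$ with the following property. Each $Y\in\XX$ is the union of two sets whose $r$-components, and $\alpha$ sets whose $R$-components, have diameter at most $D$.
\end{Proposition}

\begin{proof}
Put $M=(5r+1)(5r)^2$ and $\alpha=M2^M$. Given $R$, take $T$ from \ref{Cuts}. If $a(Y)>T$, then \ref{Cuts} applies directly, with $A$ a point and $F_1=Y$. So assume $a(Y)\le T$.

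Call an admissible complex \emph{coarse} if its mesh exceeds $T$, \emph{small} if it is not coarse and has diameter at most $T$, and \emph{active} otherwise. By (ii), an admissible complex has at most one active child.

We define a sequence $Y^0=Y,Y^1,\dots$ of complexes of mesh at most $T$, together with a graph $A$. Suppose $Y^t$ is defined, and let $a$ be its mesh.
\begin{itemize}
\item If $Y^t$ has no active child, stop, and let $A$ be a point.
\item If it has an active child $Y'$ and $a>5r$, stop, and let $A$ be the factor $S_a(Y'^{(1)})$ of $Y^t$.
\item If it has an active child $Y'$ and $a\le5r$, put $Y^{t+1}=Y'$.
\end{itemize}
By (i), the sequence has at most $5r+1$ terms. All its terms and all their children have width at most $5r$. For $Y^0$ and its child this follows from the definition of $\XX$. For the children of $Y^t$ with $t\ge1$ it follows from (iii), because $a(Y^{t-1})\le5r$.

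Let $F$ be the product of all the coarse children of all the $Y^t$. It is a product of at most $M$ graphs, each subdivided with mesh greater than $T$. We define $f\colon Y\to A\times F$ by working down the sequence. At $Y^t$, apply $p$ to every factor other than $A$. Keep $A$ and the coarse children, forget the small children, and continue with $Y^{t+1}$ if it exists. If $Y^t$ is a box, forget it.

Each forgotten factor has diameter at most $5rT$, and their number is bounded in terms of $r$. Each $p$ used satisfies \eqref{Stretch} with $a\le T$ and $\Delta=15r$. Thus there is $L$, depending only on $r$ and $T$, with
$$d(f(x),f(y))\le d(x,y)\le L\big(d(f(x),f(y))+1\big).$$
The preimages under $f$ of the sets given by \ref{Cuts} are as required.
\end{proof}

\begin{proof}[Proof of part a) of \ref{Main}]
We may assume $r\le R$ are integers. The graphs attached to the ray with index $k>R$ form an $R$-disjoint family. By \ref{Uniform}, their union is covered by two sets of $r$-dimension zero and $\alpha$ sets of $R$-dimension zero. The remaining graphs form a bounded set, and the ray is the union of two sets of $R$-dimension zero. So the first assertion holds, with $\alpha+3$ in place of $\alpha$.

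Given $r_1\le r_2\le\dots$, apply it with $r=r_2$, and then with $R=r_{\alpha+5}$. This yields asymptotic property C.
\end{proof}

\section{Chain complexes with supports}

We need a measure of the complexity of $Y$ relative to a family of subsets. It has to behave well under decompositions, and it has to allow the formation of spaces of maps. Nerves of covers meet the first requirement, and chain complexes meet both.

All chain complexes are finite-dimensional over $\FF$, and negative degrees are allowed. We write $\deg Z\le d$ if $Z_k=0$ for $k>d$. The cellular chain complex of $W$ is $C(W)$, so that $C(W\times W')=C(W)\otimes C(W')$.

\begin{Definition}
A \textbf{complex over $W$} is a chain complex $Z$ with a homogeneous basis in which every basis element $\tau$ has a \textbf{support} $|\tau|\subset W$. We require that $|\tau|\subset|\tau'|$ whenever $\tau'$ occurs in $\partial\tau$.

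For $B\subset W$, let $Z(B)$ be the span of those $\tau$ for which $|\tau|\cap B\ne\emptyset$. It is a subcomplex.
\end{Definition}

The example to keep in mind is the nerve of a cover, where the support of a simplex is the intersection of the corresponding sets.

\begin{Definition}
Let $W$ be a product of graphs and $Z$ a complex over $W$. A chain map $\phi$ to $Z$ from $C(W)$, or from the chains of a connected subcomplex of $W$, is \textbf{controlled} if $\phi(\sigma)\in Z(|\sigma|)$ for every cube $\sigma$. The images of all vertices are homologous, and $\phi$ is \textbf{essential} if they are not boundaries.

A class $\SS$ \textbf{dominates $W$ in degree $d$} if there are a complex $Z$ over $W$, with $\deg Z\le d$ and all supports in $\SS$, and an essential controlled chain map $C(W)\to Z$.
\end{Definition}

In the last definition we may assume that all supports are nonempty and that $Z$ vanishes in negative degrees. Indeed, pass to $Z(W)$ and divide by its part of negative degree.

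The first lemma is a form of the Lebesgue covering theorem.

\begin{Lemma}\label{Box}
Let $D$ and $L>2(d+1)D$ be positive integers. The sets of diameter at most $D$ do not dominate $W=[0,L]^{d+1}$ in degree $d$.
\end{Lemma}

\begin{proof}
Suppose $\phi\colon C(W)\to Z$ is a domination. Choose a linear map $\epsilon\colon Z_0\to\FF$ that vanishes on boundaries and equals $1$ on the images of vertices. Choose points $z_\tau\in|\tau|$. If $\tau'$ occurs in $\partial\tau$, then $d(z_\tau,z_{\tau'})\le D$.

In this proof, neighborhoods are taken in the $\ell^\infty$ metric. So the neighborhoods of cubes are boxes, and they are acyclic. By induction on the degree we obtain a chain map $\psi\colon Z\to C(W)$ such that $\psi(\tau)=\epsilon(\tau)z_\tau$ in degree $0$, and $\psi(\tau)$ lies in the $kD$-neighborhood of $z_\tau$ in degree $k$.

Both $\psi\phi$ and the identity preserve the augmentation, and both send each cube into its $(d+1)D$-neighborhood. By the acyclic carrier theorem they differ by $\partial H+H\partial$, where $H$ also sends each cube into that neighborhood.

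Let $c$ be the sum of all $(d+1)$-cubes. Then $\phi(c)=0$ and $H(c)=0$ for reasons of degree, so $c=H(\partial c)$. The right-hand side lies in the $(d+1)D$-neighborhood of the boundary of $W$, and the left-hand side does not.
\end{proof}

The second lemma shows that supports can be decomposed, at a cost in degree that does not depend on $W$.

\begin{Lemma}\label{Refine}
Suppose the cubes of $W$ have diameter at most $w$, and $\SS$ is a family of subsets that dominates $W$ in degree $d$. If $\SS$ is $(n,w)$-decomposable over a family $\QQ$ of subsets of $W$, then the subsets of the sets $N_w(Q)$, $Q\in\QQ$, dominate $W$ in degree $(d+1)(n+2)$.
\end{Lemma}

\begin{proof}
Let $\phi\colon C(W)\to Z$ be a domination, with $Z$ in degrees $0,\dots,d$. Let $\le$ be the partial order on the basis generated by declaring $\tau'<\tau$ when $\tau'$ occurs in $\partial\tau$. Its chains have at most $d+1$ elements. Fix a decomposition of every support $|\tau|$ into colored pieces. No compatibility between these decompositions is assumed.

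Define a simplicial complex $\Gamma$. Its vertices are the pairs $(\tau,Q)$, where $Q$ is a colored piece of $|\tau|$. A set of vertices is a simplex if the elements $\tau$ in it are pairwise comparable, and no two of its vertices have both the same $\tau$ and the same color. Thus a simplex has at most $(d+1)(n+1)$ vertices. Let $\Gamma_\mu$ be the full subcomplex on the vertices with $\tau\ge\mu$. Since $\Gamma_\mu\subset\Gamma_{\mu'}$ for $\mu'\le\mu$,
$$\tilde Z=\bigoplus_\mu\ \mu\otimes C(\Gamma_\mu)$$
is a subcomplex of $Z\otimes C(\Gamma)$, and $\deg\tilde Z\le(d+1)(n+2)$. The formula
$$|\mu\otimes\gamma|=|\mu|\cap\bigcap_{(\tau,Q)\in\gamma}N_w(Q)$$
makes $\tilde Z$ a complex over $W$ with supports of the required kind. The augmentation of $C(\Gamma)$ gives a chain map $\pi\colon\tilde Z\to Z$.

For a cube $\sigma$, let $\tilde Z_\sigma$ be the span of those $\mu\otimes\gamma$ for which $|\mu|$ and all the pieces occurring in $\gamma$ meet $|\sigma|$. These subcomplexes increase with $\sigma$. Also $\tilde Z_\sigma\subset\tilde Z(|\sigma|)$, because $\diam|\sigma|\le w$.

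Fix $\mu$ with $|\mu|\cap|\sigma|\ne\emptyset$, and let $Q_0$ be a piece of $|\mu|$ that meets $|\sigma|$. No other piece of $|\mu|$ of the same color meets $|\sigma|$. Therefore the simplices $\gamma$ with $\mu\otimes\gamma\in\tilde Z_\sigma$ form a cone with apex $(\mu,Q_0)$. Filtering by the degree of $\mu$, we conclude that $\pi\colon\tilde Z_\sigma\to Z(|\sigma|)$ is surjective and has acyclic kernel.

We now lift $\phi$ by induction on the dimension of $\sigma$. Choose $c\in\tilde Z_\sigma$ with $\pi c=\phi(\sigma)$. Then $\partial c+\tilde\phi(\partial\sigma)$ is a cycle in that kernel, so it equals $\partial c'$ for some $c'$ in the kernel. Put $\tilde\phi(\sigma)=c+c'$. The chain map $\tilde\phi$ is controlled, and it is essential because $\pi\tilde\phi=\phi$.
\end{proof}

\section{Products of one-dimensional skeleta}

The $1$-skeleton of a complex is dominated in degree $1$ by its edges, however complicated the complex is. In this section we show that a long product of $1$-skeleta nevertheless retains the complexity of one of the complexes.

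\begin{Definition}
Let $P\subset W_1\times\dots\times W_N$. A \textbf{$j$-slice} of $P$ is a set of the form
$$\{x_j\mid (x_1,\dots,x_N)\in P\text{ and }x_l\in|\sigma_l|\text{ for all }l>j\}\subset W_j,$$
where $\sigma_l$ is a cube of $W_l$ for each $l>j$.
\end{Definition}

The asymmetry is essential. The earlier coordinates are free, while each later coordinate is confined to one cube. So a $j$-slice of $P$ embeds in $P$ with an error that does not involve the diameters of $W_j,\dots,W_N$.

\begin{Theorem}\label{Skeleta}
Let $d\ge0$ and $N=2^d$. For $j=1,\dots,N$, let $W_j$ be a product of graphs, and let $\SS_j$ be a family of subsets of $W_j$ that does not dominate $W_j$ in degree $d$. Suppose $Z$ is a complex over $W_1\times\dots\times W_N$ such that $\deg Z\le d$ and, for each $j$, all $j$-slices of all supports belong to $\SS_j$. Then no controlled chain map
$$\phi\colon C\big(W_1^{(1)}\times\dots\times W_N^{(1)}\big)\to Z$$
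is essential.
\end{Theorem}

\begin{proof}
We use induction on $d$. The plan is to extend $\phi$ over the higher skeleta of the last factor $W=W_N$. Each step uses up one block of the other factors.

Divide the first $2^d-1$ factors into consecutive blocks of $2^{d-1},2^{d-2},\dots,1$ factors. Let $A_k$, for $1\le k\le d$, be the product of the graphs $W_j^{(1)}$ in the $k$-th block, and fix a vertex $x_k\in A_k$. Put $B_k=A_k\times\dots\times A_d$, and let $B_{d+1}$ be a point. If $E$ is a subset of $B_k\times W$, we write $Z(E)$ for the span of those $\tau$ whose support has a projection to $B_k\times W$ that meets $E$.

We construct chain maps
$$\phi_k\colon C(B_k)\otimes C(W^{(k)})\to Z,\qquad k=1,\dots,d+1,$$
such that $\phi_k(b\otimes\kappa)\in Z(|b|\times|\kappa|)$ for all cubes $b$ and $\kappa$, and such that $\phi_k$ sends vertices to images of vertices under $\phi$. Start with $\phi_1=\phi$.

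Suppose $\phi_k$ is defined and $k\le d$. For cubes $b$ of $B_{k+1}$ and $\kappa$ of $W^{(k)}$, put
$$\phi_{k+1}(b\otimes\kappa)=\phi_k(x_k\otimes b\otimes\kappa).$$

Now fix a $(k+1)$-cube $\kappa$ of $W$. Let $M$ be the space of linear maps $f\colon C(B_{k+1})\to Z$ such that $f(b)\in Z(|b|\times|\kappa|)$ for every cube $b$. Give $f$ degree $i$ if it raises degrees by $k+i$. With the differential $f\mapsto\partial f+f\partial$, this is a chain complex, and
$$\deg M\le d-k.$$
It has a basis consisting of the maps $[b,\tau]$ with $\tau\in Z(|b|\times|\kappa|)$, where $[b,\tau]$ sends $b$ to $\tau$ and all other cubes to zero. Let the support of $[b,\tau]$ be the set of those $x\in A_k$ for which $\{x\}\times|b|\times|\kappa|$ meets the projection of $|\tau|$ to $B_k\times W$.

The differential of $[b,\tau]$ is a sum of elements $[b,\tau']$, with $\tau'$ occurring in $\partial\tau$, and elements $[b',\tau]$, with $b$ a face of $b'$. Their supports contain that of $[b,\tau]$. So $M$ is a complex over the product of the complexes $W_j$ in the $k$-th block. For $j$ in that block, every $j$-slice of the support of $[b,\tau]$ is a $j$-slice of $|\tau|$, and so it belongs to $\SS_j$.

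Define $\theta\colon C(A_k)\to M$ by
$$\theta(x)(b)=\phi_k(x\otimes b\otimes\partial\kappa).$$
Since $\partial\kappa$ is a $k$-cycle, $\theta$ is a chain map of degree zero. It is controlled because $\phi_k$ is. The block has $2^{d-k}$ factors, and $\SS_j$ does not dominate $W_j$ in degree $d-k$. By the inductive hypothesis, $\theta$ is not essential. Hence $\theta(x_k)=\partial f+f\partial$ for some $f\in M$ of degree $1$. Put $\phi_{k+1}(b\otimes\kappa)=f(b)$. This element lies in $Z(|b|\times|\kappa|)$, and
$$\partial\phi_{k+1}(b\otimes\kappa)=\theta(x_k)(b)+f(\partial b)=\phi_{k+1}(b\otimes\partial\kappa)+\phi_{k+1}(\partial b\otimes\kappa).$$
Doing this for every $(k+1)$-cube $\kappa$ defines $\phi_{k+1}$.

We arrive at $\phi_{d+1}\colon C(W^{(d+1)})\to Z$. If $d=0$, there are no blocks, and this map is $\phi$ itself. Since $Z$ vanishes in degrees above $d$, the extension of $\phi_{d+1}$ by zero is a chain map $C(W)\to Z$. It is controlled when $Z$ is made into a complex over $W$ by projecting the supports. These projections are $N$-slices, so they belong to $\SS_N$. Therefore $\phi_{d+1}$ is not essential, and neither is $\phi$.
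\end{proof}

\section{Failure of finite decomposition complexity}

In this section we prove part b) of \ref{Main}. We show that a family of weak FDC always fails to dominate some admissible complex.

\begin{Definition}
A family $\PP$ of metric spaces is \textbf{$(d;w_1,w_2)$-deficient} if for all $\lambda\ge1$ and all $a_0$ there is an admissible complex $Y$ such that
\begin{itemize}
\item[1.] $Y$ has mesh at least $a_0$ and width at most $w_1$,
\item[2.] the children of $Y$ have width at most $w_2$,
\item[3.] $\PP^\lambda$ does not dominate $Y$ in degree $d$.
\end{itemize}
It is \textbf{$d$-deficient} if it is $(d;w_1,w_2)$-deficient for some $w_1$ and $w_2$.
\end{Definition}

\begin{Proposition}\label{Widths}
If $\PP$ is $(d;w_1,w_2)$-deficient, then it is $(d;2^d,w_1)$-deficient. Consequently, every $d$-deficient family is $(d;2^d,2^d)$-deficient.
\end{Proposition}

\begin{proof}
Let $\lambda$ and $a_0$ be given. Put $N=2^d$, choose an integer $a\ge\max(a_0,w_2,2)$, and put $L=(3w_1+1)a$.

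We choose admissible complexes $Y_1,\dots,Y_N$ one after another. Suppose the $Y_i$ with $i<j$ are known. Put
$$\mu_j=L\Big(N+Nw_1+\sum_{i<j}\diam Y_i\Big),$$
and take $\lambda_j$ so large that a $\mu_j$-embedding followed by a $\lambda$-embedding is a $\lambda_j$-embedding. By hypothesis there is an admissible $Y_j$ that is not dominated by $\PP^{\lambda_j}$ in degree $d$, has width at most $w_1$, has children of width at most $w_2$, and has mesh greater than $a$ and greater than all $\diam Y_i$ with $i<j$.

Conditions (i)--(iii) of \ref{Admissible} hold. So $Y=\prod_j S_a(Y_j^{(1)})$ is admissible, of mesh $a$ and width $2^d$, and its children have width at most $w_1$. Suppose $\phi\colon C(Y)\to Z$ is a domination by $\PP^\lambda$ in degree $d$.

Let $p\colon Y\to\prod_jY_j$ be the product of the projections $p_j\colon S_a(Y_j^{(1)})\to Y_j$. Make $Z$ a complex over $\prod_jY_j$ by replacing each support $|\tau|$ with $p(|\tau|)$. Choose a vertex $s_j(v)\in p_j^{-1}(v)$ for every vertex $v$ of $Y_j$. For every edge $uv$, choose a path from $s_j(u)$ to $s_j(v)$ in $p_j^{-1}\{u,v\}$. These choices define chain maps $s_j\colon C(Y_j^{(1)})\to C(S_a(Y_j^{(1)}))$. The composition
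$$\phi\circ(s_1\otimes\dots\otimes s_N)\colon C\big(Y_1^{(1)}\times\dots\times Y_N^{(1)}\big)\to Z$$
is essential, and it is controlled with respect to the new supports.

Let $E$ be a $j$-slice of $p(|\tau|)$, defined by cubes $\sigma_l$ for $l>j$. For $y\in E$, choose $g(y)\in|\tau|$ such that $p(g(y))$ has $j$-th coordinate $y$ and has $l$-th coordinate in $|\sigma_l|$ for all $l>j$. The cubes $\sigma_l$ have diameter at most $w_1$. So \eqref{Stretch}, applied in each coordinate, gives
$$d(y,y')\le d(g(y),g(y'))\le L\,d(y,y')+\mu_j.$$
Thus $g$ is a $\mu_j$-embedding of $E$ in $|\tau|$, and $E\in\PP^{\lambda_j}$. This contradicts \ref{Skeleta}.

For the last assertion, apply the first one twice.
\end{proof}

\begin{Proposition}\label{Deficient}
A family of weak FDC is $d$-deficient for every $d\ge0$.
\end{Proposition}

\begin{proof}
We check that the families that are $d$-deficient for every $d$ form a class with the two properties in \ref{DefFDC}.

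If $\PP$ is bounded, then so is $\PP^\lambda$ for each $\lambda$. By \ref{Box}, $\PP$ is $(d;d+1,1)$-deficient.

Now suppose there is $n$ such that, for every $r$, the family $\PP$ is $(n,r)$-decomposable over a family that is deficient in all degrees. Fix $d$, and put
$$d'=(d+1)(n+2),\qquad w=2^{d'}.$$
We show that $\PP$ is $(d;w,w)$-deficient.

Let $\lambda$ and $a_0$ be given. Put $r=\lambda w+\lambda$, and choose a $d'$-deficient family $\QQ$ over which $\PP$ is $(n,r)$-decomposable. Pulling the decompositions back along $\lambda$-embeddings shows that $\PP^\lambda$ is $(n,w)$-decomposable over $\QQ^\lambda$. There is $\lambda'$, depending only on $\lambda$ and $w$, such that in any finite metric space all subsets of the $w$-neighborhood of a member of $\QQ^\lambda$ belong to $\QQ^{\lambda'}$.

By \ref{Widths}, $\QQ$ is $(d';w,w)$-deficient. So there is an admissible $Y$ of mesh at least $a_0$, which has width at most $w$, whose children have width at most $w$, and which is not dominated by $\QQ^{\lambda'}$ in degree $d'$. The cubes of $Y$ have diameter at most $w$. By \ref{Refine}, $\PP^\lambda$ does not dominate $Y$ in degree $d$.
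\end{proof}

\begin{proof}[Proof of part b) of \ref{Main}]
Suppose $\PP=\{X\}$ has weak FDC. By \ref{Deficient} and \ref{Widths}, it is $(0;1,1)$-deficient. So some $Y\in\XX$ is not dominated by $\PP^1$ in degree $0$.

However, $Y$ embeds isometrically in $X$, so $Y\in\PP^1$. Let $Z=\FF$, placed in degree $0$, and give its generator the support $Y$. The augmentation $C(Y)\to Z$ is essential and controlled, a contradiction.
\end{proof}

\begin{Remark}
One can see where the proof uses the right to choose scales adaptively. In \ref{Widths}, the constant $\lambda_j$ depends on the diameters of $Y_1,\dots,Y_{j-1}$. Those complexes were built to defeat decompositions that had already been made. In \ref{Deficient}, the constant $\lambda_j$ then determines the next scale $r$.
\end{Remark}

\section{Connections to the Higson corona}

Following \cite{DM}, we call $S^n$ a \textbf{large scale absolute extensor} of a metric space $M$ if every slowly oscillating function from a subset of $M$ to $S^n$ has a slowly oscillating extension over $M$. We use two facts from that paper.

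1. If $S^n$ is a large scale absolute extensor of $M$ and $m\ge n$, then for every $s$ there is $t$ such that each cover of $M$ by $m+2$ sets with Lebesgue number greater than $t$ has a refinement of multiplicity at most $m+1$ and Lebesgue number greater than $s$ \cite[5.2 and 5.4]{DM}.

2. If $M$ is proper, then $S^n$ is a large scale absolute extensor of $M$ if and only if $\dim\nu M\le n$ \cite[7.2]{DM}.

The next proposition is \cite[6.2]{DM} with straight FDC in place of finite asymptotic dimension. We state only the implication that needs a hypothesis.

\begin{Proposition}\label{Extensor}
If $M$ has straight FDC and $S^n$ is a large scale absolute extensor of $M$, then $\asdim M\le n$.
\end{Proposition}

\begin{proof}
Say that a family of subsets of $M$ has \emph{type $(k,r)$} if each member is a union of $k$ sets whose $r$-components are bounded, with one bound for the whole family.

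We claim that for $m\ge n$ and $r>0$ there is $R$ such that type $(m+2,R)$ implies type $(m+1,r)$. Take $t$ from fact 1 for $s=(m+2)r$, and put $R=r+4t+4$. Suppose $A=A_0\cup\dots\cup A_{m+1}$, where the $R$-components of the $A_i$ have diameter at most $D$. The sets
$$U_i=N_{2t+2}(A_i)\cup(M\setminus A)$$
cover $M$ with Lebesgue number greater than $t$. Amalgamating the members of a refinement given by fact 1, we get a cover by sets $V_i\subset U_i$ of multiplicity at most $m+1$ and Lebesgue number greater than $s$.

For $x\in A$ put $I_k(x)=\{i\mid N_{kr}(x)\subset V_i\}$. The sets $I_0(x)\supset\dots\supset I_{m+1}(x)$ are nonempty and have at most $m+1$ elements. So we can color $x$ by some $k\in\{0,\dots,m\}$ with $I_k(x)=I_{k+1}(x)$. If $x$ and $y$ both have color $k$ and $d(x,y)\le r$, then $I_k(x)=I_{k+1}(x)\subset I_k(y)$, and by symmetry $I_k(x)=I_k(y)$. Thus an $r$-component of a color class lies in one set $V_i\cap A\subset N_{2t+2}(A_i)$. Its diameter is then at most $D+4t+4$. This proves the claim.

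Iterating the claim, we find $\rho(r)>r$ such that type $(2n+2,\rho(r))$ implies type $(n+1,r)$. Given $r_0>0$, put $r_i=\rho(r_{i-1})$, and take families $\PP_0=\{M\},\dots,\PP_k$ as in the definition of straight FDC. The bounded family $\PP_k$ has type $(n+1,r_k)$. If $\PP_i$ has type $(n+1,r_i)$, then $\PP_{i-1}$ has type $(2n+2,r_i)$, and hence type $(n+1,r_{i-1})$. So $\{M\}$ has type $(n+1,r_0)$ for every $r_0$, which means that $\asdim M\le n$.
\end{proof}

Fact 2, \ref{Extensor} and the inequality $\dim\nu M\le\asdim M$ of \cite{DKU} give the following.

\begin{Corollary}
If $M$ is an unbounded proper metric space with straight FDC, then $\dim\nu M=\asdim M$, whether or not this number is finite.
\end{Corollary}

This applies to all infinite countable linear groups and elementary amenable groups, which have FDC. It also applies to the graph $X$ of \ref{Main}, which does not.

\end{document}
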